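\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amssymb,mathtools,hyperref}
\numberwithin{equation}{section}

\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ddc}{dd^c}

\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmsub}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{On the Calabi conjecture for adjoint foliated structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ff$ be a log canonical foliation of any rank on a compact K\"ahler manifold $X$, and let $0\le t<1$. We show that the form $(1-t)\Ric(\omega)+t\Ric(\omega|_{T_\Ff})$ can be prescribed arbitrarily within its cohomology class, by a unique metric with bounded potentials in each K\"ahler class. This property characterizes log canonical foliations. We construct the corresponding Einstein metrics when $tK_\Ff+(1-t)K_X$ is a big $\mathbb Q$-divisor and, under a condition on the $\alpha$-invariant, when it is anti-ample. The leaves need not be algebraic.

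We deduce a Beauville--Bogomolov decomposition for adjoint foliated structures with numerically trivial canonical class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All manifolds and varieties in this paper are complex and connected.

Foliations are increasingly studied through \emph{adjoint foliated structures}, that is, triples $(X,\Ff,t)$ with canonical class
$$K_t:=tK_\Ff+(1-t)K_X,\qquad 0\le t\le 1;$$
see \cite{PS19,SS23,CHL24}. For algebraically integrable foliations and $t<1$, Cascini, Han, Liu, Meng, Spicer, Svaldi and Xie \cite{CHL25} obtained finite generation when $K_t$ is big and boundedness when $-K_t$ is ample. Papazachariou \cite{Pap26} has since developed K-stability for these structures. For foliations with transcendental leaves we refer to the survey \cite{CS26}, and to Liu's construction of minimal models described in \cite[Section 1]{Tra26}.

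Compared with the theory of varieties, these results leave two gaps.
\begin{enumerate}
\item \emph{Canonical metrics.} The three signs of $K_X$ correspond to the three kinds of K\"ahler--Einstein metrics \cite{Aub78,Yau78,Tia87}. The known canonical metrics for foliations are either leafwise \cite{Bru03} or transverse, and the latter presuppose a transverse K\"ahler structure \cite{ElK90}. See also \cite{DMR26} for an equation coupling a leafwise and a transverse metric.
\item \emph{The Calabi--Yau case.} Between general type and Fano lies the case $K_t\equiv0$. For $t=0$ it is described by the Beauville--Bogomolov decomposition \cite{Bea83}, which rests on Yau's theorem.
\end{enumerate}
We address both, for foliations of arbitrary rank whose leaves may be transcendental.

A K\"ahler metric $\omega$ on $X\setminus\Sing\Ff$ induces a Hermitian metric on $T_\Ff$. Let $\Ric_\Ff(\omega)$ be its first Chern form. This is a form on $X\setminus\Sing\Ff$, and not only along the leaves. We define the \emph{adjoint Ricci form} by
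$$\Ric_t(\omega):=t\Ric_\Ff(\omega)+(1-t)\Ric(\omega).$$
Thus $-\Ric_t(\omega)$ is the curvature of the metric $h_\omega$ that $\omega$ induces on $K_t$. We call a closed positive $(1,1)$-current on $X$ an \emph{admissible metric} if it has bounded local potentials and is a smooth K\"ahler form on $X\setminus\Sing\Ff$.

The first theorem solves the Calabi problem for $\Ric_t$. Its case $t=0$ is Yau's theorem.

\begin{alphthm}\label{thm: calabi}
Let $\Ff$ be a log canonical foliation on a compact K\"ahler manifold $X$, let $t\in[0,1)$, and let $\chi$ be a smooth closed real $(1,1)$-form in $-c_1(K_t)$. Then every K\"ahler class contains exactly one admissible metric $\omega$ such that
$$\Ric_t(\omega)=\chi\quad\text{on }X\setminus\Sing\Ff.$$
Moreover, $\omega$ dominates a smooth K\"ahler form on $X$.

Conversely, a foliation on $X$ is log canonical if for each $t\in[0,1)$ this equation has an admissible solution for some $\chi$ and some K\"ahler class.
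\end{alphthm}

The log canonical singularities of the minimal model program are therefore exactly the ones allowed by the equation. The next two theorems give Einstein metrics of nonzero sign. We write $\mathbf B_+$ for the augmented base locus.

\begin{alphthm}\label{thm: general type}
Let $\Ff$ be a log canonical foliation on a smooth projective variety $X$, and let $t\in[0,1)$ be a rational number such that $K_t$ is big. Let $m$ be sufficiently divisible and let $s_0,\dots,s_N$ be a basis of $H^0(X,mK_t)$. Then there is a unique K\"ahler metric $\omega$ on $X\setminus(\Sing\Ff\cup\mathbf B_+(K_t))$ such that
$$\Ric_t(\omega)=-\omega\quad\text{and}\quad\log\sum_j|s_j|^2_{h_\omega}\text{ is bounded}.$$
If $R(X,K_t)$ is finitely generated, then $\omega$ does not depend on $m$.
\end{alphthm}

Finite generation holds when $K_t$ is ample, and by \cite[Theorem A]{CHL25} it holds whenever $\Ff$ is algebraically integrable.

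\begin{alphthm}\label{thm: fano}
Let $\Ff$ be a log canonical foliation on a smooth projective variety $X$ and let $t\in[0,1)$. Assume that $-K_t$ is ample and that Tian's invariant satisfies $\alpha(X,-K_t)>\frac1{1-t}$. Then $-c_1(K_t)$ contains an admissible metric with $\Ric_t(\omega)=\omega$.
\end{alphthm}

The metrics of Theorem \ref{thm: calabi} satisfy a Bochner principle, although they are singular and we do not control the sign of their Ricci curvature. This leads to the following algebraic statement.

\begin{alphthm}\label{thm: decomposition}
Let $\Ff$ be a log canonical foliation on a smooth projective variety $X$, and assume that $K_t\equiv0$ for some $t\in(0,1)$. Then $X$ has a finite \'etale cover
$$X'=R\times A\times Y_1\times\dots\times Y_l,$$
where $R$ is rationally connected, $A$ is an abelian variety, and each $Y_j$ is a simply connected irreducible Calabi--Yau or holomorphic symplectic manifold. The induced foliation $\Ff'$ satisfies
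$$T_{\Ff'}=T_{\mathcal G}\oplus\bigoplus_{j\in J}T_{Y_j}$$
for a subset $J\subset\{1,\dots,l\}$ and a foliation $\mathcal G$ on $R\times A$ invariant under translation by $A$.
\end{alphthm}

The scope of these results has three limits. We prove no new case of the conjecture on good minimal models in \cite[Conjecture 2.1]{CHL25}. Theorem \ref{thm: fano} is only a sufficient condition, and we do not relate the existence of a metric to K-stability. Finally, we do not treat $t=1$, where the equation ceases to be elliptic.

\section{More on the main results and outline of the proofs}

\subsection{Arbitrary singularities}
For any foliation $\Ff$ on $X$, consider the threshold
$$t_0:=\sup\{t\in[0,1]\mid (X,\Ff,t)\text{ is lc}\}.$$
The foliation is log canonical exactly when $t_0=1$. Theorem \ref{thm: calabi} is thus a special case of the following analytic description of $t_0$.

\begin{thmsub}\label{thm: threshold}
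Let $\Ff$ be a foliation on a compact K\"ahler manifold $X$ and let $t\in[0,1)$. Fix a K\"ahler class and a smooth closed real $(1,1)$-form $\chi\in-c_1(K_t)$.
\begin{enumerate}
\item If $t<t_0$, the class contains a unique admissible metric with $\Ric_t(\omega)=\chi$, and this metric dominates a K\"ahler form.
\item If $t>t_0$, the class contains no such metric.
\end{enumerate}
\end{thmsub}

We will also prove Theorems \ref{thm: general type} and \ref{thm: decomposition} under the weaker hypothesis $t<t_0$.

\subsection{The Bochner principle}
The next statement extends the method of Campana, Demailly and Peternell \cite{CDP15} for manifolds of semipositive Ricci curvature.

\begin{thmsub}\label{thm: bochner}
Let $\omega$ be the metric of Theorem \ref{thm: threshold}(1) for a form $\chi\geq0$. Let $\mathcal M$ be a pseudo-effective line bundle and let $0\ne s\in H^0(X,(\Omega_X^1)^{\otimes k}\otimes\mathcal M^{-1})$ with $k\geq1$. Then $c_1(\mathcal M)=0$ in $H^2(X,\mathbb R)$. On $X\setminus\Sing\Ff$ the section $s$ has no zeros, its image in $(\Omega^1_X)^{\otimes k}$ is parallel, and $\chi$ is nowhere positive definite.
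\end{thmsub}

\subsection{Examples}
Put $\lambda=t/(1-t)$.

For the radial foliation on $\mathbb C^n$, the cone metric $\ddc|z|^{2n/(n+\lambda)}$ satisfies $\Ric_t=0$. For $t>0$ it is singular at the origin. Equation \eqref{eq: calabi} below shows that, for $t>0$, our metrics are unbounded near every singular point of $\Ff$.

Let $\Ff$ be a log canonical foliation on $\mathbb P^n$ with $K_\Ff=\mathcal O(e)$ and $e>0$. Since $\alpha(\mathbb P^n,\mathcal O(1))=1$, Theorems \ref{thm: calabi}, \ref{thm: general type} and \ref{thm: fano} give an adjoint Einstein metric for every rational $\lambda>n/e$. Its sign changes at $\lambda=(n+1)/e$.

Let $A$ be an elliptic curve and let $\eta$ be a rational $1$-form on $\mathbb P^1$ with $k\geq3$ simple poles. The equation $dz=\eta$ defines a regular foliation on $\mathbb P^1\times A$ with $K_{2/k}\equiv0$. Hence $\mathcal G$ need not split in Theorem \ref{thm: decomposition}.

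\subsection{Outline of the proofs}
Let $\sigma$ be the twisted polyvector field defining $\Ff$. Our equations have the form
$$\omega^n\,|\sigma|_\omega^{2\lambda}=e^{\kappa\varphi+f}\omega_0^n,\qquad\omega=\omega_0+\ddc\varphi.$$
The operator is not a symmetric function of eigenvalues as in \cite{Sze18}, and it degenerates where $\sigma$ vanishes. We replace $\sigma$ by a nowhere vanishing tensor $\Sigma_\delta$, solve the resulting equation, and let $\delta\to0$. There are two main difficulties.

The first is that the regularized operator is in general not concave. We use the K\"ahler symmetries of the curvature tensor in its place. If one contracts that tensor with the symbol of the linearized operator, one obtains the adjoint Ricci form plus a nonnegative term (Lemma \ref{lem: curvature}). The Chern--Lu argument \cite{Lu68} then bounds $\omega$ from below, with constants independent of $\Sigma_\delta$. The same identity shows that the diagonal entries of the \emph{inverse} metric are subsolutions, which is enough to run the Evans--Krylov iteration. Streets and Warren \cite{SW16} used a transformed Hessian in a similar way for a different nonconcave equation.

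The second difficulty is the $L^\infty$ estimate, where the singularities of $\Ff$ enter. We do not use a resolution of singularities of $\Ff$. We principalize the ideal of coefficients of $\sigma$ in a logarithmic frame, and repeat this $m$ times. The errors made at successive steps telescope, so the last model detects log canonicity up to an error $1/m$ (Theorem \ref{thm: approximate}). This yields a bounded barrier. We conclude by comparison with an auxiliary Monge--Amp\`ere equation, an idea taken from Guo, Phong and Tong \cite{GPT23}. For big classes we add the weights of Tsuji \cite{Tsu88} and P\u aun \cite{Pau08}, as in the theory of singular K\"ahler--Einstein metrics \cite{EGZ09}.

\medskip
\noindent\textit{Plan of the paper.} Section \ref{sec: prelim} fixes notation. Section \ref{sec: barrier} constructs the barrier. Section \ref{sec: smooth} treats nowhere vanishing tensors, and Section \ref{sec: uniform} proves estimates independent of $\delta$. The existence theorems are proved in Section \ref{sec: proofs}, and Theorems \ref{thm: bochner} and \ref{thm: decomposition} in Section \ref{sec: decomposition}.

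\section{Preliminaries}\label{sec: prelim}

\subsection{Notation}
Throughout, $(X,\omega_0)$ is a compact K\"ahler manifold of dimension $n$. We put $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, and we identify the form $\frac{\sqrt{-1}}{2\pi}\sum\beta_{j\bar k}dz^j\wedge d\bar z^k$ with the Hermitian form $(\beta_{j\bar k})$. For a closed form $\theta$ we write $\theta_\varphi=\theta+\ddc\varphi$, and we write $\omega_\varphi=\omega_0+\ddc\varphi$. Integrals and $L^p$ norms of functions refer to the probability measure proportional to $\omega_0^n$. The symbols $\lesssim$ and $\asymp$ denote inequalities up to positive multiplicative constants.

There is a constant $C$ such that $\|\varphi\|_{L^1}\le C$ for all $\omega_0$-plurisubharmonic $\varphi$ with $\sup\varphi=0$. Tian's invariant $\alpha(X,[\omega_0])$ is the supremum of the numbers $a$ for which $\int e^{-a\varphi}$ is bounded on this set of functions.

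\begin{thm}[{\cite{Yau78,Kol98}}]\label{thm: yau}
Let $q>1$, and let $k$ be a smooth positive function with $\int k=1$ and $\|k\|_{L^q}\le2$. Then there is a smooth function $w$ with $\omega_w>0$, $\omega_w^n=k\omega_0^n$ and $|w|\le C$, where $C$ depends only on $\omega_0$ and $q$.
\end{thm}

\subsection{Foliations and log discrepancies}
A foliation $\Ff$ of rank $r$ is a saturated subsheaf $T_\Ff\subset T_X$ of rank $r$ closed under the Lie bracket. We assume that the given foliation has $r\geq1$. Its determinant defines a section
$$\sigma\in H^0(X,\textstyle\bigwedge^rT_X\otimes K_\Ff).$$
The zero set of $\sigma$ is $Z:=\Sing\Ff$, which has codimension at least two. We fix a smooth Hermitian metric on $K_\Ff$, with curvature form $\Theta_\Ff$.

For a prime divisor $E$ on a modification of $X$, let $a(E,X)$ and $a(E,\Ff)$ be its discrepancies. Put $\epsilon(E)=0$ if $E$ is invariant, and $\epsilon(E)=1$ otherwise. The log discrepancies are
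$$A_X(E)=a(E,X)+1\geq1,\qquad A_\Ff(E)=a(E,\Ff)+\epsilon(E).$$
As in \cite{CHL25}, $(X,\Ff,t)$ is \emph{lc} if $tA_\Ff(E)+(1-t)A_X(E)\geq0$ for all $E$, and $\Ff$ is \emph{log canonical} if this holds for $t=1$. We set
$$\lambda=\frac t{1-t},\qquad\lambda_0=\frac{t_0}{1-t_0},\qquad d=n+r\lambda,$$
allowing $\lambda_0=\infty$. If $t_0>0$, then
\begin{equation}\label{eq: lc}
A_\Ff(E)\geq-A_X(E)/\lambda_0\quad\text{for all }E.
\end{equation}

\begin{lem}\label{lem: discrepancy}
Let $E$ be a prime divisor on a smooth modification $Y\to X$. Take coordinates at a general point of $E$ with $E=\{y_1=0\}$, and let $\gamma=|dy_1/y_1|^2+\sum_{j\geq2}|dy_j|^2$. Near this point,
$$\gamma^n/\omega_0^n\asymp|y_1|^{-2A_X(E)},\qquad|\sigma|_\gamma^2\asymp|y_1|^{-2A_\Ff(E)}.$$
\end{lem}
\begin{proof}
The first formula is the definition of $a(E,X)$. Up to $\asymp$, the metric $\gamma$ does not depend on the coordinates. So we may assume that the induced foliation is spanned by $\partial_2,\dots,\partial_{r+1}$ if $E$ is invariant, and by $\partial_1,\dots,\partial_r$ otherwise. Up to a unit, $\sigma$ is $y_1^{-a(E,\Ff)}$ times the wedge product of these fields. The second formula follows, because $|\partial_1|_\gamma=|y_1|^{-1}$.
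\end{proof}

\subsection{The operator}
Let $(\mathcal E,h)$ be a Hermitian holomorphic vector bundle and $\Sigma$ a holomorphic section of $\bigwedge^rT_X\otimes\mathcal E$. For a Hermitian metric $\omega$ we define
$$M_\Sigma(\omega):=\frac{\omega^n}{\omega_0^n}\,|\Sigma|_\omega^{2\lambda},$$
where the norm uses $\omega$ on $\bigwedge^rT_X$ and $h$ on $\mathcal E$. Both factors are increasing in $\omega$, and $M_\Sigma(c\omega)=c^dM_\Sigma(\omega)$.

Let $\Sigma\ne0$ at a point, and let $\Lambda$ be the differential of $\log M_\Sigma$ at $\omega$. Explicitly,
\begin{equation}\label{eq: linearization}
\Lambda\beta=\tr\hat\beta+\lambda\frac{\langle\hat\beta\,\Sigma,\Sigma\rangle}{|\Sigma|^2},
\end{equation}
where $\hat\beta$ is the $\omega$-self-adjoint endomorphism associated with $\beta$, acting on $\bigwedge^rT_X$ as a derivation. Diagonalizing $\beta$, we see that
\begin{equation}\label{eq: elliptic}
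\tr_\omega\beta\le\Lambda\beta\le(1+\lambda)\tr_\omega\beta\quad\text{for }\beta\geq0,\qquad\Lambda\omega=d.
\end{equation}
Hence $\Lambda\beta=\sum w_j\beta(e_j,\bar e_j)$ for some $\omega$-unitary basis $e_j$ and numbers $w_j\in[1,1+\lambda]$. We write $\Ll u:=\Lambda(\ddc u)$ for the linearized operator, which is elliptic.

For $\Sigma=\sigma$ we write $M:=M_\sigma$. At a point outside $Z$, the function $\log M(\omega)$ is $\log\det\omega+\lambda\log\det(\omega|_{T_\Ff})$ up to a constant. It is therefore \emph{concave} in $\omega$. On $X\setminus Z$ we have
\begin{equation}\label{eq: ricci}
\Ric_t(\omega)=\chi_0-(1-t)\ddc\log M(\omega),\qquad\chi_0:=(1-t)\Ric(\omega_0)-t\Theta_\Ff.
\end{equation}
Given $\chi\in-c_1(K_t)$, write $\chi_0=\chi+(1-t)\ddc f$ with $f$ smooth. A pluriharmonic function on $X\setminus Z$ extends to $X$ and is constant. So $\Ric_t(\omega)=\chi$ is equivalent to
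\begin{equation}\label{eq: calabi}
M(\omega)=e^{f+c}\quad\text{on }X\setminus Z,\text{ for some }c\in\mathbb R.
\end{equation}

\section{Approximate resolutions and barriers}\label{sec: barrier}

In this section we turn the inequalities \eqref{eq: lc} into a pointwise estimate. We assume that $t<t_0$.

\begin{defn}
Let $Z'\supset Z$ be a proper closed analytic subset of $X$. A \emph{log model along $Z'$} is a composition $\pi\colon Y\to X$ of blow-ups with smooth centers lying over $Z'$, such that $D=\pi^{-1}(Z')$ is a simple normal crossing divisor. We identify $Y\setminus D$ with $X\setminus Z'$. A \emph{log metric} is a smooth Hermitian metric $\gamma$ on $T_Y(-\log D)$, and we put $V=\gamma^n/\omega_0^n$.
\end{defn}

For each component $E$ of $D$, let $s_E$ be a defining section, measured with a smooth metric for which $|s_E|\le1$. Since $K_Y+D=\pi^*K_X+\sum A_X(E)E$, we have
\begin{equation}\label{eq: volume}
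V\asymp\prod_E|s_E|^{-2A_X(E)}.
\end{equation}

\begin{thm}\label{thm: approximate}
Let $m\geq1$, and let $\mathfrak c$ be an ideal sheaf whose zero set lies in $Z'$. There is a log model along $Z'$ on which $\mathfrak c$ becomes invertible and
$$|\sigma|_\gamma^2\gtrsim V^{-1/\lambda_0-1/m}\quad\text{on }X\setminus Z'.$$
\end{thm}
\begin{proof}
We construct a tower $(Y_k,D_k)$ with log metrics $\gamma_k$, starting from $Y_0=X$, $D_0=0$ and $\gamma_0=\omega_0$. On $Y_k$, regard $\sigma$ as a meromorphic section of $\bigwedge^rT_{Y_k}(-\log D_k)$ twisted by the pullback of $K_\Ff$. Its coefficients generate a fractional ideal $\mathfrak b_k$, which is trivial over $X\setminus Z'$. By principalization \cite{Wlo09}, there is a log model $(Y_{k+1},D_{k+1})$ along $Z'$ which dominates $Y_k$ and on which $\mathfrak b_k$ and $\mathfrak c$ become invertible.

Put $V_k=\gamma_k^n/\omega_0^n$ and $N_k=|\sigma|^2_{\gamma_k}$. The differential of $Y_{k+1}\to Y_k$ preserves logarithmic tangent bundles. Therefore the eigenvalues of $\gamma_{k+1}$ with respect to $\gamma_k$ are bounded below. Any product of $r$ of them is then $\lesssim$ the product of all of them, so
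\begin{equation}\label{eq: monotone}
V_k\lesssim V_{k+1},\qquad N_k\lesssim N_{k+1}\lesssim N_k\,V_{k+1}/V_k.
\end{equation}

On $Y_{k+1}$, both $V_k$ and $N_k$ are comparable to monomials:
$$V_k\asymp\prod|s_E|^{-2a_E},\qquad N_k\asymp\prod|s_E|^{-2b_E},$$
where $E$ runs over the components of $D_{k+1}$. Read the last inequality of \eqref{eq: monotone} at a general point of $E$. By Lemma \ref{lem: discrepancy} it gives $A_\Ff(E)\le b_E+A_X(E)-a_E$. With \eqref{eq: lc} we get
$$b_E\geq-A_X(E)/\lambda_0+a_E-A_X(E).$$
This holds for every $E$, so by \eqref{eq: volume}
$$N_k\gtrsim V_{k+1}^{-1/\lambda_0}\,\frac{V_k}{V_{k+1}}\quad\text{on all of }X\setminus Z'.$$
For $k<m$ we have $N_k\lesssim N_m$ and $V_{k+1}\lesssim V_m$. Multiplying over $k=0,\dots,m-1$ and using $V_0=1$, we obtain $N_m^m\gtrsim V_m^{-m/\lambda_0-1}$. We take $Y=Y_m$.
\end{proof}

\begin{prop}[Barrier]\label{prop: barrier}
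Let $p>1$ satisfy $p\lambda<\lambda_0$. Choose $m$ with $\lambda(1/\lambda_0+1/m)<1/p$, and let $(Y,D)$ be given by Theorem \ref{thm: approximate}. Let $\theta\geq0$ be a smooth closed $(1,1)$-form on $Y$ such that $[\theta]-G$ is a K\"ahler class for some effective $\mathbb R$-divisor $G$ supported on $D$. Then there are smooth functions $\rho\le0$ and $0<\psi\le1$ on $X\setminus Z'$ with the following properties.
\begin{enumerate}
\item $\rho\to-\infty$ along $D$, and $\theta_\rho$ extends to a K\"ahler form $\omega_Y$ on $Y$.
\item $\theta_\psi$ is positive definite and $\theta_\psi\geq\theta/2$.
\item $M(\theta_\psi)\to\infty$ along $D$.
\item The function $g:=|\sigma|_{\theta_\psi}^{-2\lambda}$ lies in $L^p(X)$.
\end{enumerate}
\end{prop}
\begin{proof}
Adding a small multiple of $D$, we may assume that $G=\sum g_EE$ with every $g_E>0$. Then (1) holds for $\rho=\sum g_E\log|s_E|^2$ plus a suitable smooth function.

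Fix $0<\epsilon\le1/2$ and put $\ell_E=\log|s_E|^2$ and $\beta_E=\frac{\sqrt{-1}}{2\pi}\partial\ell_E\wedge\bar\partial\ell_E$. We have
$$\ddc|s_E|^{2\epsilon}\geq\epsilon^2|s_E|^{2\epsilon}\beta_E-C\omega_Y,\qquad\omega_Y+\sum\beta_E\asymp\gamma.$$
For small $a>0$, the function $u=\rho+a\sum(|s_E|^{2\epsilon}-1)\le0$ therefore satisfies $\theta_u\gtrsim\prod|s_E|^{2\epsilon}\,\gamma$. As in \cite{CG09}, we make it bounded by taking $\psi=e^{\epsilon u}$. Then
$$\theta_\psi\geq(1-\epsilon\psi)\theta+\epsilon\psi\,\theta_u,$$
which proves (2). Since $A_X(E)\geq1$, this inequality and \eqref{eq: volume} also give $\theta_\psi\gtrsim V^{-\eta}\gamma$ with $\eta=\epsilon(1+\sum g_E)$.

Put $b=\lambda(r\eta+1/\lambda_0+1/m)$, and take $\epsilon$ so small that $bp<1$ and $b+n\eta<1$. By Theorem \ref{thm: approximate},
$$g\lesssim V^b,\qquad M(\theta_\psi)\gtrsim V^{1-n\eta-b}.$$
The second inequality gives (3). The first gives (4), because the measure $V^{bp}\omega_0^n=V^{bp-1}\gamma^n$ has finite mass by \eqref{eq: volume}.
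\end{proof}

Since $\pi$ is a composition of blow-ups, the proposition applies to $Z'=Z$ and $\theta=\pi^*\omega_0$. Except in the proof of Theorem \ref{thm: general type}, the letters $\rho,\psi,g$ refer to this case. The function $\psi':=(\psi+\rho)/2$ is then bounded above and satisfies $\omega_{\psi'}\geq\omega_\psi/2$. Thus
\begin{equation}\label{eq: exhaustion}
\psi'\to-\infty\quad\text{and}\quad M(\omega_{\psi'})\to\infty\quad\text{along }Z.
\end{equation}

\section{Nowhere vanishing tensors}\label{sec: smooth}

Here we solve the equation for an arbitrary $\Sigma$ without zeros. No concavity is used.

If $s$ is a nonvanishing holomorphic section of a Hermitian bundle with Chern curvature $\Theta$, then
\begin{equation}\label{eq: log norm}
\ddc\log|s|^2(\xi,\bar\xi)=\frac{|(\nabla_\xi s)^\perp|^2-\langle\Theta(\xi,\bar\xi)s,s\rangle}{|s|^2},
\end{equation}
where $\perp$ denotes the component orthogonal to $s$. Let $\omega$ be K\"ahler with curvature $\mathcal R$. With $e_j$ and $w_j$ as above, define the Hermitian form
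$$Q(\xi,\bar\xi):=\sum_jw_j\langle\mathcal R(e_j,\bar e_j)\xi,\xi\rangle.$$
Applying $\Lambda$ to \eqref{eq: log norm} for a section $s$ of $(\Omega^1_X)^{\otimes k}\otimes\mathcal E'$, where $\mathcal E'$ is any Hermitian holomorphic bundle, we get
\begin{equation}\label{eq: bochner}
\Ll\log|s|^2=\frac{\sum w_j|(\nabla_{e_j}s)^\perp|^2+\langle Qs,s\rangle-\langle(\Lambda\Theta_{\mathcal E'})s,s\rangle}{|s|^2}.
\end{equation}
Here $Q$ acts on each cotangent factor by the transpose of $\hat Q$, so $\langle Qs,s\rangle\geq0$ when $Q\geq0$.

\begin{lem}\label{lem: curvature}
Let $\omega$ be K\"ahler on an open set where $\Sigma\neq0$. Then
$$Q\geq-\ddc\log M_\Sigma(\omega)-C\omega_0,$$
where $C$ depends only on $\lambda$, $\omega_0$ and $h$. For $\Sigma=\sigma$ we have
\begin{equation}\label{eq: Q foliation}
Q(\xi,\bar\xi)=\frac{\Ric_t(\omega)(\xi,\bar\xi)}{1-t}+\lambda\frac{|(\nabla_\xi\sigma)^\perp|^2}{|\sigma|^2}.
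\end{equation}
\end{lem}
\begin{proof}
By the K\"ahler symmetries, $Q(\xi,\bar\xi)=\sum w_j\langle\mathcal R(\xi,\bar\xi)e_j,e_j\rangle$. This is $\Lambda\beta$ for the form $\beta$ with $\hat\beta=\mathcal R(\xi,\bar\xi)$. By \eqref{eq: linearization},
$$Q(\xi,\bar\xi)=\Ric(\omega)(\xi,\bar\xi)+\lambda\frac{\langle\mathcal R(\xi,\bar\xi)\Sigma,\Sigma\rangle}{|\Sigma|^2}.$$
Formula \eqref{eq: log norm} for $s=\Sigma$ turns this into
$$Q(\xi,\bar\xi)=\bigl(\Ric(\omega_0)-\ddc\log M_\Sigma(\omega)\bigr)(\xi,\bar\xi)+\lambda\frac{|(\nabla_\xi\Sigma)^\perp|^2-\langle\Theta_{\mathcal E}(\xi,\bar\xi)\Sigma,\Sigma\rangle}{|\Sigma|^2}.$$
The inequality follows, and \eqref{eq: ricci} gives \eqref{eq: Q foliation}.
\end{proof}

\begin{prop}[Lower bound]\label{prop: lower bound}
Assume that $\Sigma$ has no zeros. Let $\theta$, $\varphi$ and $u$ be smooth on $X$, with $\theta$ closed and $\omega=\theta_\varphi$ K\"ahler. Let $v\le0$ be smooth outside a proper analytic subset, possibly empty, along which it tends to $-\infty$. Assume that
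\begin{gather*}
\osc\varphi\le C_0,\qquad u\le C_0,\qquad\ddc u\geq-C_0\omega_0,\qquad\theta_v\geq C_0^{-1}\omega_0,\\
\ddc\log M_\Sigma(\omega)\le C_0\omega+C_0\omega_0+\ddc u.
\end{gather*}
Then $\omega\geq C^{-1}e^{u+Cv}\omega_0$, where $C$ depends only on $C_0,\lambda,\omega_0,h$ and not on $\Sigma$.
\end{prop}
\begin{proof}
By Lemma \ref{lem: curvature}, $Q\geq-C_0\omega-\beta$ with $\beta=C\omega_0+\ddc u\geq0$. Apply \eqref{eq: bochner} to the identity, viewed as a section $s$ of $\Omega_X^1\otimes\mathcal E'$ with $\mathcal E'=(T_X,\omega_0)$. Then $|s|^2=S:=\tr_\omega\omega_0$. The eigenvalues of $\hat\beta$ are at most $\tr_\omega\beta\le\Lambda\beta$, and $|\Lambda\Theta_{\mathcal E'}|\le CS$ by \eqref{eq: elliptic}. Therefore $\Ll\log S\geq-C_0-\Lambda\beta-CS$, and so
$$\Ll(\log S+u)\geq-C_1-C_1S.$$
On the other hand, $\Ll(v-\varphi)=\Lambda\theta_v-d\geq S/C_0-d$. Put $a=C_0(C_1+1)$. The function $\log S+u+a(v-\varphi)$ attains its maximum at a point where $v$ is smooth, and there $S\le C_1+ad$. Hence $\log S+u+av\le C$ everywhere. Finally, $\omega\geq\omega_0/S$.
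\end{proof}

\begin{prop}[Interior estimates]\label{prop: interior}
Let $\omega=\theta_\varphi$ be a smooth K\"ahler form on a coordinate ball $B$, with $M_\Sigma(\omega)=e^{\kappa\varphi+f}$ for a constant $\kappa$. Assume that on $B$
$$|\kappa|+|\varphi|\le C_0,\qquad\omega\geq C_0^{-1}\omega_0,\qquad|\Sigma|_{\omega_0}\geq C_0^{-1}.$$
For $k\geq2$ and $B'\Subset B$ we have $\|\varphi\|_{C^{k+1,\alpha}(B')}\le C$. The constants $\alpha>0$ and $C$ depend only on $C_0$, the background data, and bounds for $\|f\|_{C^k}$, $\|\theta\|_{C^{k+1}}$ and $\|\Sigma\|_{C^{k+1}}$.
\end{prop}
\begin{proof}
The hypotheses bound $|\Sigma|_\omega$ from below, so the equation bounds $\omega^n/\omega_0^n$ from above. Thus $\omega\asymp\omega_0$, and $\Ll$ is uniformly elliptic. The Laplacian of $\varphi$ is bounded, so after shrinking $B$ the function $\kappa\varphi+f$ has a bounded Lipschitz constant.

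Let $H(x)$ be the matrix of the dual metric of $\omega$ on the cotangent space. For a constant unit covector $\zeta$ put $b_\zeta=H(\zeta,\bar\zeta)$. Since $\ddc(\kappa\varphi+f)\le C\omega_0$, Lemma \ref{lem: curvature} and \eqref{eq: bochner} give
\begin{equation}\label{eq: subsolution}
\Ll b_\zeta\geq b_\zeta\,\Ll\log b_\zeta\geq-C.
\end{equation}

Regard $\log M_\Sigma$ as a function of the point and of the dual metric. On the convex set $\{C^{-1}\le H\le C\}$ it is Lipschitz in the point, and by \eqref{eq: elliptic} its derivative in $H$ is bounded and uniformly negative definite. By the equation and the mean value theorem, for any $x,y$ there is a Hermitian matrix $P$ with $C^{-1}\le P\le C$ and
$$|\tr P(H(x)-H(y))|\le C|x-y|.$$
The compact set of such $P$ lies in the interior of a cone spanned by finitely many positive matrices of rank one. Hence there are fixed unit covectors $\zeta_1,\dots,\zeta_N$, such that the functions $b_j=b_{\zeta_j}$ determine $H$ linearly and
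\begin{equation}\label{eq: relation}
\Bigl|\sum_j\mu_j\bigl(b_j(x)-b_j(y)\bigr)\Bigr|\le C|x-y|\quad\text{for some }\mu_j=\mu_j(x,y)\in[C^{-1},C].
\end{equation}

We now follow the Evans--Krylov iteration \cite[Section 17.4]{GT01}. Fix concentric balls $B_R\subset B_{2R}\Subset B$. Put $o(R)=\sum_j\osc_{B_R}b_j$ and $v_j=\sup_{B_{2R}}b_j-b_j$. By \eqref{eq: subsolution} and the weak Harnack inequality \cite[Theorem 9.22]{GT01}, for some $p_0>0$ we have
$$\Bigl(\frac1{|B_R|}\int_{B_R}v_j^{p_0}\Bigr)^{1/p_0}\le C\bigl(\inf_{B_R}v_j+R^2\bigr)\le C\bigl(o(2R)-o(R)+R^2\bigr).$$
In \eqref{eq: relation}, let $x$ minimize $b_i$ on $\overline{B_{2R}}$. This gives $b_i(y)-\inf_{B_{2R}}b_i\le C\sum_{j\ne i}v_j(y)+CR$. Adding $v_i(y)$ and summing over $i$, we get $o(2R)\le C\sum_jv_j(y)+CR$ for all $y\in B_R$. Consequently
$$o(2R)\le C\bigl(o(2R)-o(R)+R\bigr).$$
By \cite[Lemma 8.23]{GT01}, $o(R)\le CR^\alpha$. Thus $\omega$ is bounded in $C^\alpha$, and $\varphi$ in $C^{2,\alpha}$. The remaining bounds follow by differentiating the equation and applying Schauder estimates.
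\end{proof}

\begin{thm}\label{thm: smooth}
Assume that $\Sigma$ has no zeros. Let $\theta$ be a K\"ahler form, $f$ a smooth function and $\kappa>0$. Then there is a smooth function $\varphi$ with $\theta_\varphi>0$ and $M_\Sigma(\theta_\varphi)=e^{\kappa\varphi+f}$.
\end{thm}
\begin{proof}
Replace $f$ by $sf+(1-s)\log M_\Sigma(\theta)$ for $s\in[0,1]$. At $s=0$ the function $\varphi=0$ is a solution. The set of $s$ admitting a solution is open, since $\Ll-\kappa\colon C^{2,\alpha}\to C^\alpha$ is invertible. Evaluating the equation at a maximum and at a minimum of $\varphi$ bounds $|\varphi|$. Proposition \ref{prop: lower bound} with $u=v=0$, followed by Proposition \ref{prop: interior}, bounds all derivatives. So the set is also closed.
\end{proof}

\section{Uniform estimates}\label{sec: uniform}

We return to the foliation and assume that $t<t_0$. Let $\mathcal E=K_\Ff\oplus\Omega^r_X$, where the second summand carries the metric induced by $\omega_0$. For $0<\delta\le1$, the section
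$$\Sigma_\delta:=(\sigma,\delta\cdot\id)\in H^0(X,\textstyle\bigwedge^rT_X\otimes\mathcal E)$$
has no zeros. We write $M_\delta:=M_{\Sigma_\delta}\geq M$.

\begin{lem}\label{lem: oscillation}
Let $\varphi$ be smooth with $\omega_\varphi>0$ and $\sup\varphi=0$. Assume that $M_\delta(\omega_\varphi)\le\Phi$, where $\Phi$ is continuous and $\|g\Phi\|_{L^q}\le C_0$ for some $q>1$. Then $\varphi\geq-C$, where $C$ depends only on $C_0,q,d$ and $\omega_0$.
\end{lem}
\begin{proof}
Put $g_\delta=|\Sigma_\delta|_{\omega_\psi}^{-2\lambda}\le g$. This function is continuous on $X\setminus Z$, and it is bounded because $\omega_\psi\geq\omega_0/2$. Fix $1<q'<q$. The closed set $U=\{\varphi\le-T\}$ has measure at most $C/T$. By H\"older's inequality we can choose $T$, depending only on the stated data, such that
$$G:=3^{d+1}\mathbf 1_U\,g_\delta\Phi\quad\text{satisfies}\quad\|G\|_{L^{q'}}<1.$$
Extend $G$ to $Z$ by its supremum. It is then upper semicontinuous, so there is a smooth positive $k_0\geq G$ with $\|k_0\|_{L^{q'}}<1$. Apply Theorem \ref{thm: yau} to $k=k_0+1-\int k_0$. We obtain $w$ with $|w|\le C$ and $\omega_w^n\geq G\omega_0^n$.

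For $0<\epsilon<1/3$, the function $\varphi-\frac13(\psi+w)-\epsilon\rho$ attains its minimum at some $x\notin Z$. At $x$ we have $\omega_\varphi\geq\frac13(\omega_\psi+\omega_w)$. Estimating the two factors of $M_\delta$ separately, we find at $x$
$$\Phi\geq M_\delta(\omega_\varphi)\geq3^{-d}\,\frac{\omega_w^n}{\omega_0^n}\,|\Sigma_\delta|^{2\lambda}_{\omega_\psi}\geq3\cdot\mathbf 1_U\Phi.$$
Thus $x\notin U$, and the minimum is at least $-T-C$. Letting $\epsilon\to0$ gives the lemma.
\end{proof}

Fix a number $\tau_1$ as follows. Either $\tau_1=0$, or $\Ff$ is log canonical and $0<\tau_1<\alpha(X,[\omega_0])$. For $\tau\in[-1,\tau_1]$ consider the equation
\begin{equation}\label{eq: regularized}
M_\delta(\omega_\varphi)=e^{f-\tau\varphi+c},\qquad\omega_\varphi>0,\qquad\sup\varphi=0,
\end{equation}
in the unknowns $\varphi$ and $c\in\mathbb R$.

\begin{prop}\label{prop: uniform}
Every smooth solution of \eqref{eq: regularized} satisfies $|c|+|\varphi|\le C$ and $\omega_\varphi\geq C^{-1}\omega_0$. The constant $C$ is independent of $\delta$ and $\tau$, and depends on $f$ only through a bound for $\|f\|_{C^2}$.
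\end{prop}
\begin{proof}
At a maximum of $\varphi$ we have $e^{f+c}\le M_\delta(\omega_0)$, so $c\le C$. Hence $M_\delta(\omega_\varphi)\le\Phi:=Ce^{-\tau_1\varphi}$. If $\tau_1=0$, then $g\Phi$ is bounded in $L^p$. Otherwise $\Phi$ is bounded in $L^a$ for some $a>1$. In that case $\lambda_0=\infty$, so we may take $p$ as large as we like in Proposition \ref{prop: barrier}, and $g\Phi$ is bounded in some $L^q$ with $q>1$. In both cases Lemma \ref{lem: oscillation} bounds $\varphi$.

Next, $\ddc\log M_\delta(\omega_\varphi)=\ddc f-\tau(\omega_\varphi-\omega_0)\le\omega_\varphi+C\omega_0$. Proposition \ref{prop: lower bound} with $u=v=0$ gives $\omega_\varphi\geq C^{-1}\omega_0$. Evaluating \eqref{eq: regularized} at a fixed point outside $Z$ now bounds $c$ from below.
\end{proof}

\begin{prop}\label{prop: regularized}
For smooth $f$, every $\delta\in(0,1]$ and $\tau=\tau_1$, equation \eqref{eq: regularized} has a smooth solution.
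\end{prop}
\begin{proof}
For fixed $\delta$, Propositions \ref{prop: uniform} and \ref{prop: interior} bound all derivatives of solutions on the whole of $X$. Solutions with $\tau<0$ exist by Theorem \ref{thm: smooth}. Letting $\tau\to0$ gives a solution with $\tau=0$. This settles the case $\tau_1=0$.

By approximation, the equation with $\tau=0$ has a solution $\varphi=\mathcal S(f)$ for every $f\in C^2(X)$, and $\mathcal S$ maps each bounded set into a bounded subset of some $C^{3,\alpha}(X)$. This solution is unique. Indeed, the difference of two solutions satisfies a linear elliptic equation without zeroth order term and with constant right-hand side, so it is constant by the strong maximum principle. It follows that $\mathcal S\colon C^2(X)\to C^2(X)$ is compact and continuous.

Consider the homotopy $(u,\tau)\mapsto\mathcal S(f-\tau u)$ for $\tau\in[0,\tau_1]$. It is constant in $u$ at $\tau=0$. Its fixed points are smooth by elliptic regularity and solve \eqref{eq: regularized}, so they are bounded in $C^2(X)$. The Leray--Schauder theorem \cite[Theorem 11.6]{GT01} provides a fixed point at $\tau=\tau_1$.
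\end{proof}

\section{Proof of the existence theorems}\label{sec: proofs}

\begin{proof}[Proof of Theorem \ref{thm: threshold}]
Take $\omega_0$ in the given class and $f$ as in \eqref{eq: calabi}.

\medskip\noindent\textbf{Step 1.} We prove existence for $t<t_0$. Let $(\varphi_\delta,c_\delta)$ solve \eqref{eq: regularized} with $\tau=0$. By Propositions \ref{prop: uniform} and \ref{prop: interior}, along a sequence $\delta\to0$ we have $c_\delta\to c$ and $\varphi_\delta\to\varphi$ smoothly on compact subsets of $X\setminus Z$. The limit is bounded, satisfies $\omega_\varphi\geq C^{-1}\omega_0$, and solves \eqref{eq: calabi}. Bounded plurisubharmonic functions extend uniquely across analytic sets. So $\omega_\varphi$ extends to an admissible metric dominating $C^{-1}\omega_0$.

\medskip\noindent\textbf{Step 2.} We prove uniqueness for $t<t_0$. Let $\varphi_1,\varphi_2$ be bounded solutions of \eqref{eq: calabi} with constants $c_1\geq c_2$. By \eqref{eq: exhaustion}, there is an open neighborhood $U\neq X$ of $Z$ such that $M(\omega_{\psi'})>e^{f+c_1}$ on $U\setminus Z$. For $0<\epsilon<1$, the function $(1-\epsilon)\varphi_1+\epsilon\psi'-\varphi_2$ attains its maximum at some $x\notin Z$. There
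$$\omega_{\varphi_2}\geq(1-\epsilon)\omega_{\varphi_1}+\epsilon\omega_{\psi'}.$$
If $x\in U$, the concavity of $\log M$ gives $c_2>c_1$, which is false. So $x\in X\setminus U$. Letting $\epsilon\to0$, we see that $\varphi_1-\varphi_2$ attains its supremum on the compact set $X\setminus U$.

On the connected set $X\setminus Z$ we have $\Ll'(\varphi_1-\varphi_2)=c_1-c_2\geq0$, where $\Ll'$ is the average of the linearized operators along the segment joining the two metrics. By the strong maximum principle, $\varphi_1-\varphi_2$ is constant.

\medskip\noindent\textbf{Step 3.} We show that $(X,\Ff,t)$ is lc if an admissible solution $\omega$ exists. By \eqref{eq: calabi}, $M(\omega)\gtrsim1$. Let $E$, $y_j$ and $\gamma$ be as in Lemma \ref{lem: discrepancy}, on a polydisc whose part outside $E$ embeds in $X\setminus Z$. On this polydisc $\omega=\ddc\phi$ with $\phi$ bounded and plurisubharmonic.

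In the coordinates $(\log y_1,y_2,\dots,y_n)$ the metric $\gamma$ is Euclidean. Consider balls of a fixed small radius centered at $(-k,0,\dots,0)$, for $k\gg0$. Integration by parts against a cutoff function bounds the integral of $\tr_\gamma\omega$ over these balls independently of $k$. Hence there are points $x_k$ with $y_1(x_k)\to0$ at which $\omega\le C\gamma$. At these points Lemma \ref{lem: discrepancy} gives
$$1\lesssim M(\omega)\lesssim M(\gamma)\asymp|y_1|^{-2(A_X(E)+\lambda A_\Ff(E))}.$$
Therefore $A_X(E)+\lambda A_\Ff(E)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: calabi}]
Apply Theorem \ref{thm: threshold}, recalling that $\Ff$ is log canonical exactly when $t_0=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: general type}]
We only assume that $t<t_0$. Put $Z'=Z\cup\mathbf B_+(K_t)$ and $\kappa=1/(1-t)$.

\medskip\noindent\textbf{Step 1.} We rewrite the problem as a scalar equation. We have $h_\omega=M(\omega)^{t-1}h_0$, where $h_0$ is a smooth metric on $K_t$ with curvature $-\chi_0$. Put
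$$\nu=\frac1m\log\sum|s_j|^2_{h_0},\qquad\theta=-\chi_0+\ddc\nu,\qquad\varphi=(1-t)\log M(\omega)-\nu.$$
Then $\log\sum|s_j|^2_{h_\omega}=-m\varphi$, and $-\Ric_t(\omega)=\theta_\varphi$ by \eqref{eq: ricci}. So we must show that there is a unique bounded smooth function $\varphi$ on $X\setminus Z'$ with
\begin{equation}\label{eq: big}
\theta_\varphi>0,\qquad M(\theta_\varphi)=e^{\kappa(\varphi+\nu)}.
\end{equation}

Choose an ample $\mathbb Q$-divisor $H$ such that the stable base locus of $K_t-H$ is $\mathbf B_+(K_t)$. Take $m$ so divisible that $mt$ is an integer, $mH$ is very ample, and $|m(K_t-H)|$ has this base locus. The base ideals $\mathfrak a'$ of $|m(K_t-H)|$ and $\mathfrak a$ of $|mK_t|$ then satisfy $\mathfrak a'\subset\mathfrak a$.

Take the log model $\pi\colon Y\to X$ along $Z'$ from Proposition \ref{prop: barrier}, with $\mathfrak c=\mathfrak a\mathfrak a'$. Write $\mathfrak a\mathcal O_Y=\mathcal O_Y(-mG_1)$ and $\mathfrak a'\mathcal O_Y=\mathcal O_Y(-mG_2)$, so that $G_2\geq G_1$. The form $m\theta$ is the pullback of a Fubini--Study form by a morphism defined on $Y$. Thus $\theta$ is smooth and semipositive on $Y$. The class
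$$[\theta]-(G_2-G_1)=\bigl(\pi^*(K_t-H)-G_2\bigr)+\pi^*H$$
is the sum of a nef class and $\pi^*H$. It becomes ample after subtracting a small effective exceptional divisor. So Proposition \ref{prop: barrier} provides $\rho$, $\psi$ and $\omega_Y$ for this $\theta$.

\medskip\noindent\textbf{Step 2.} We regularize on $Y$. Let $M'$ and $M'_\delta$ be the operators attached to $(Y,\omega_Y)$ and the induced foliation, which is regular outside $D$. The function $\log(M'/M)$ does not depend on the metric at which it is evaluated. Both it and $\nu$ are linear combinations of the $\log|s_E|^2$ plus smooth functions on $Y$. Hence \eqref{eq: big} reads
$$M'(\theta_\varphi)=e^{\kappa\varphi+f^+-f^-},\qquad f^\pm=\sum c_E^\pm\log|s_E|^2+\text{smooth},\quad c_E^\pm\geq0.$$
Since $M(\theta_\psi)\gtrsim1$ and $\nu$ is bounded above,
\begin{equation}\label{eq: big subsolution}
M'(\theta_\psi)\gtrsim e^{f^+-f^-}.
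\end{equation}

Define $f_\delta^-$ by replacing each $|s_E|^2$ by $|s_E|^2+\delta$. Define $f^+_\delta$ in the same way, using a parameter $\delta'\le\delta$ so small that
\begin{equation}\label{eq: big regularization}
e^{f_\delta^+-f_\delta^-}\le e^{f^+-f^-}+M'_\delta(\delta\omega_Y).
\end{equation}
This is possible because the last term is continuous and positive on $Y$. The smooth functions $f_\delta^\pm\geq f^\pm$ are uniformly bounded above and satisfy $\ddc f_\delta^\pm\geq-C\omega_Y$. By Theorem \ref{thm: smooth} there are K\"ahler forms $\omega_\delta=\theta+\delta\omega_Y+\ddc\varphi_\delta$ on $Y$ with
$$M_\delta'(\omega_\delta)=e^{\kappa\varphi_\delta+f_\delta^+-f_\delta^-}.$$

\medskip\noindent\textbf{Step 3.} We pass to the limit. At a maximum of $\kappa\varphi_\delta+f_\delta^+$ we have $\omega_\delta\le C\omega_Y$, so the equation bounds this maximum from above. Thus $\kappa\varphi_\delta\le C-f^+$, and $\int\varphi_\delta\le C$. Since $\ddc\varphi_\delta\geq-C\omega_Y$, it follows that $\sup\varphi_\delta\le C$.

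For $0<\epsilon<1/2$, the function $\varphi_\delta-\psi/2-\epsilon\rho$ attains its minimum outside $D$. At that point $\omega_\delta\geq\theta_\psi/2+\delta\omega_Y$. By \eqref{eq: big subsolution} and \eqref{eq: big regularization}, there we have
$$M'_\delta(\omega_\delta)\geq\max\{2^{-d}M'(\theta_\psi),\,M'_\delta(\delta\omega_Y)\}\geq C^{-1}e^{f_\delta^+-f_\delta^-},$$
and so $\varphi_\delta\geq-C$ at the minimum point. Letting $\epsilon\to0$ gives $\varphi_\delta\geq-C$ on $Y$.

Finally, $\ddc\log M'_\delta(\omega_\delta)\le\kappa\omega_\delta+C\omega_Y+\ddc f_\delta^+$. Proposition \ref{prop: lower bound}, with $u=f_\delta^+$ and $v=\rho$, bounds $\omega_\delta$ from below on compact subsets of $Y\setminus D$. By Proposition \ref{prop: interior}, a subsequence of $\varphi_\delta$ converges smoothly there to a bounded solution of \eqref{eq: big}.

\medskip\noindent\textbf{Step 4.} We prove uniqueness. Let $\varphi_1,\varphi_2$ be bounded solutions. At a maximum of $(1-\epsilon)\varphi_1+\epsilon\rho-\varphi_2$ we have $(1-\epsilon)\theta_{\varphi_1}\le\theta_{\varphi_2}$, and hence $\kappa(\varphi_1-\varphi_2)\le-d\log(1-\epsilon)$. The maximum is therefore at most $C\epsilon$ for small $\epsilon$. Letting $\epsilon\to0$ gives $\varphi_1\le\varphi_2$, and equality follows by symmetry.

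If $R(X,mK_t)$ is generated in degree one, the boundedness conditions for $m$ and for any multiple of $m$ are equivalent. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: fano}]
Take $\omega_0\in-c_1(K_t)$, write $\chi_0=\omega_0+(1-t)\ddc f$, and put $\tau_1=1/(1-t)$. By Proposition \ref{prop: regularized}, equation \eqref{eq: regularized} has a solution with $\tau=\tau_1$ for each $\delta$. Propositions \ref{prop: uniform} and \ref{prop: interior} let us pass to the limit, as in Step 1 of the proof of Theorem \ref{thm: threshold}. We obtain an admissible metric with $M(\omega_\varphi)=e^{f-\tau_1\varphi+c}$. By \eqref{eq: ricci}, $\Ric_t(\omega_\varphi)=\omega_\varphi$.
\end{proof}

\section{Calabi--Yau adjoint foliated structures}\label{sec: decomposition}

In this last section we prove the Bochner principle and the decomposition theorem. The operator $\Ll$ and the form $Q$ are those of the singular metric $\omega=\omega_\varphi$ and the tensor $\sigma$ on $X\setminus Z$.

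\begin{proof}[Proof of Theorem \ref{thm: bochner}]
By \eqref{eq: Q foliation}, $Q\geq\chi/(1-t)\geq0$. Fix a smooth metric on $\mathcal M$ with curvature $\Theta$, and a quasi-plurisubharmonic function $\phi$ with $\Theta+\ddc\phi\geq0$. The function
$$u=\log|s|^2_\omega+\phi$$
is upper semicontinuous on $X\setminus Z$. It is bounded above, because $\omega\geq C^{-1}\omega_0$.

Suppose that $w$ is smooth and that $u-w$ has a finite local maximum at $x$. Then $\Theta+\ddc(w-\log|s|^2)\geq0$ at $x$. By \eqref{eq: bochner},
\begin{equation}\label{eq: viscosity}
\Ll w\geq\Ll\log|s|^2-\Lambda\Theta\geq0\quad\text{at }x.
\end{equation}
The concavity of $\log M$ gives
$$\Ll(\psi'-\varphi)\geq\log M(\omega_{\psi'})-\log M(\omega).$$
By \eqref{eq: exhaustion}, the right-hand side is positive on $U\setminus Z$ for some open neighborhood $U\ne X$ of $Z$. For $\epsilon>0$ the function $u+\epsilon(\psi'-\varphi)$ attains its maximum on $X\setminus Z$, and by \eqref{eq: viscosity} it does so outside $U$. Letting $\epsilon\to0$, we see that $u$ attains its supremum.

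Hopf's barrier proof of the strong maximum principle \cite[Section 3.2]{GT01} uses only upper semicontinuity and property \eqref{eq: viscosity}. Therefore $u$ is constant. In particular, on $X\setminus Z$ the section $s$ has no zeros and $\phi$ is smooth. Formula \eqref{eq: bochner} now expresses $0=\Ll u$ as a sum of nonnegative terms, so
\begin{equation}\label{eq: vanishing}
(\nabla s)^\perp=0,\qquad\langle Qs,s\rangle=0,\qquad\Theta+\ddc\phi=0\quad\text{on }X\setminus Z.
\end{equation}
The first equality says that the image of $s$ is parallel. The second shows that $\chi$ is nowhere positive definite there. A closed positive $(1,1)$-current supported in codimension two vanishes, so the third gives $c_1(\mathcal M)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: decomposition}]
We only assume that $0<t<t_0$. Admissible solutions pull back under finite \'etale covers, so by Theorem \ref{thm: threshold} this hypothesis is inherited by such covers. Let $\omega$ be an admissible metric with $\Ric_t(\omega)=0$.

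\medskip\noindent\textbf{Step 1.} We show that the maximal rationally connected fibration is locally constant. If $X$ is rationally connected, the theorem is trivial. Otherwise the base has dimension $k\geq1$, and a smooth model of it has pseudo-effective canonical class \cite{GHS03,BDPP13}. This gives a pseudo-effective line bundle $\mathcal M$ and a nonzero section $s\in H^0(X,\Omega^k_X\otimes\mathcal M^{-1})$, whose kernel at a general point is the tangent space of the fiber.

By Theorem \ref{thm: bochner}, the kernel of $s$ is a parallel subbundle $T_1$ of the tangent bundle of $X\setminus Z$. So is its orthogonal complement $T_2$. Parallel subbundles are holomorphic and integrable. The projection onto $T_1$ extends across $Z$ by Hartogs' theorem, and we obtain a splitting $T_X=T_1\oplus T_2$ into integrable subbundles.

The general leaf of $T_1$ is compact and rationally connected. A regular foliation with such a leaf is given by a smooth morphism \cite[Corollary 2.11]{Hor07}, say $p\colon X\to B$. The base $B$ is projective, since it parametrizes the fibers as a component of the Hilbert scheme. The bundle $T_2$ is a flat holomorphic connection for $p$, so $p$ is locally constant.

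The section $s$ trivializes $p^*K_B\otimes\mathcal M^{-1}$ outside $Z$, hence everywhere. Since $c_1(\mathcal M)=0$, we get $K_B\equiv0$. By \cite{Bea83}, after a finite \'etale cover we may assume that $B=A\times Y$, where $A$ is an abelian variety and $Y=\prod Y_j$ is as in the statement. As $Y$ is simply connected,
$$X_0:=p^{-1}(\{0\}\times Y)\cong R\times Y$$
with $R$ rationally connected. The smooth morphism $X\to A$ thus has simply connected fibers, and it is the Albanese map.

\medskip\noindent\textbf{Step 2.} We split off $A$. Let $\Gamma$ be the identity component of the algebraic subgroup of $\operatorname{Aut}^0(X)$ preserving $\Ff$.

Let $\eta\neq0$ be a holomorphic $1$-form. The proof of Theorem \ref{thm: bochner}, with trivial $\mathcal M$ and $\phi=0$, shows that $\eta$ has constant norm and spans a parallel line. So $\eta$ is parallel. Its metric dual $\xi$ is a parallel field of type $(1,0)$. It is therefore holomorphic and extends to $X$. By \eqref{eq: vanishing}, $Q(\xi,\bar\xi)=0$. Since $\lambda>0$, formula \eqref{eq: Q foliation} gives $(\nabla_\xi\sigma)^\perp=0$, that is, $\nabla_\xi T_\Ff\subset T_\Ff$. Because $\nabla\xi=0$, this means $[\xi,T_\Ff]\subset T_\Ff$. Thus $\xi$ lies in the Lie algebra of $\Gamma$, and $\eta(\xi)\ne0$. It follows that the homomorphism $\Gamma\to A$ is surjective.

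By the uniqueness in Theorem \ref{thm: threshold}, $\Gamma$ preserves $\omega$. Suppose that $\Gamma$ contains $\mathbb G_a$ or $\mathbb G_m$. A general orbit of this subgroup lies in $X\setminus Z$. Along the orbit map, $\omega$ pulls back to a nonzero invariant form, which has infinite area. But the orbit map extends to $\mathbb P^1$ and $\omega$ has bounded potentials, so the area is finite. This is a contradiction. By Chevalley's theorem, $\Gamma$ is an abelian variety.

Choose an abelian subvariety $A'\subset\Gamma$ mapping isogenously onto $A$. The action map $A'\times X_0\to X$ is the base change of $A'\to A$, so it is finite and \'etale. Replacing $X$ by this cover, we may assume that $X=R\times A\times Y$ and that $\Ff$ is invariant under $A$.

\medskip\noindent\textbf{Step 3.} We decompose the foliation. For general $x\in R\times A$, the slice $Y_x=\{x\}\times Y$ meets $Z$ in codimension at least two. So $T_\Ff$ induces a saturated subsheaf of
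$$T_X|_{Y_x}=\bigl(T_x(R\times A)\otimes\mathcal O_Y\bigr)\oplus\bigoplus_jT_{Y_j}.$$
Its first Chern class vanishes, because $\lambda K_\Ff\equiv-K_X$ and $K_X|_{Y_x}$ is trivial.

Give the first summand a flat metric and each $Y_j$ a Ricci-flat K\"ahler metric. The sum is then Hermite--Einstein of slope zero. A saturated subsheaf of degree zero in such a bundle is a parallel subbundle \cite[Chapter V, Section 8]{Kob87}. The holonomy group is the product of those of the $Y_j$, and each factor acts irreducibly and nontrivially on its own summand. Hence
$$T_\Ff|_{Y_x}=(W_x\otimes\mathcal O_Y)\oplus\bigoplus_{j\in J}T_{Y_j}$$
outside $Z$, for a subspace $W_x\subset T_x(R\times A)$ and a subset $J$. The set $J$ is the same for general $x$. The spaces $W_x$ are the fibers of $T_\Ff\cap T_{R\times A}$ on a general slice $R\times A\times\{y\}$, so they define an $A$-invariant foliation $\mathcal G$ on $R\times A$. The saturated subsheaves $T_\Ff$ and $T_{\mathcal G}\oplus\bigoplus_{j\in J}T_{Y_j}$ of $T_X$ agree generically, and are therefore equal.
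\end{proof}

\end{document}
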